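# Approximate pure Nash equilibria of linear congestion games and cut games are PLS-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a constant ε > 0 for which computing a (1+ε)-approximate pure Nash equilibrium is PLS-complete in congestion games with linear latencies, in routing games with linear latencies, and in cut games. For polynomial latencies of degree d with nonnegative coefficients, the hardness factor is 2^{Ω(d)}, while the best known algorithms achieve 2^{O(d log d)}. Constant-factor hardness persists under every linear local tolling mechanism with finite price of anarchy. The proof uses PCPs of proximity to pass a solution from players of small weight to players of exponentially larger weight.

## 1. Introduction

In a congestion game each player chooses a set of resources from a given family. She pays the sum of their latencies ℓ_e(x_e), where x_e is the number of users of e. In a *network* game her strategies are the paths from her source to her sink. A game has *degree d* if its latencies are polynomials of degree at most d with nonnegative coefficients. An *α-equilibrium* is a pure profile in which no player's cost exceeds α times her cost after a unilateral deviation.

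In a *cut game* the players are the vertices of a graph with positive edge weights. Each chooses one of two sides and earns the weight of her cut edges. In an α-equilibrium nobody can multiply her payoff by more than α by switching.

Paccagnan, Chandan, Ferguson and Marden [1] determined the best equilibrium efficiency that local tolls can guarantee, and Paccagnan and Gairing [2] did the same for efficiently computable global tolls. These results do not say whether a stable pure outcome can be *found*, even approximately, with or without tolls. We show that it cannot, unless PLS problems are solvable in polynomial time.

### Previous results

**Exact equilibria.** Finding an exact pure equilibrium is PLS-complete in cut games [3] and in network congestion games [4], even with linear latencies [5]. Finding an exact mixed equilibrium of a linear network game was recently shown to be CLS-complete [6].

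**Algorithms.** Caragiannis, Fanelli, Gravin and Skopalik [7] compute (2+ε)-equilibria for d = 1 and d^{O(d)}-equilibria for fixed d. The factor d^{d+o(d)} is achieved in [8]. For d = 1 the best factor is 1.61+ε, due to Skopalik and Vijayalakshmi [9], who modify the latencies using a linear program much like that of [1]. For cut games, the factor 3+ε of [10] was improved to about 2.7371 in [11].

**Inapproximability.** Skopalik and Vöcking [12] proved PLS-hardness for every factor when latencies may be arbitrarily steep. This extends to affine latencies with negative offsets, and to degrees growing polynomially with the number of players [7]. To my knowledge, no constant-factor hardness was known for any fixed degree or for cut games, so a polynomial-time approximation scheme had not been ruled out.

### New results

**Theorem 1.** There are absolute constants ε, γ > 0 for which the following problems are PLS-complete.

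- **(a)** Find a (1+ε)-equilibrium of a cut game.
- **(b)** Find a (1+ε)-equilibrium of a congestion game with latencies a_e·x, two strategies per player, and at most two possible users per resource.
- **(c)** For any fixed d ≥ 1, find a 2^{γd}-equilibrium of a network congestion game of degree d. The network can be directed and acyclic, with two paths per player and at most four possible users per arc.

For the restricted games in (c) the threshold is therefore 2^{Θ(d)}: choosing shortest paths in the empty network gives a 4^d-equilibrium. For general games of degree d, the exponent is now known up to a factor O(log d).

A *linear local* tolling mechanism charges a·τ(x) on a resource of latency a·x^d, for a fixed function τ ≥ 0. By [1, Theorem 1], linearity is no loss when optimizing the price of anarchy with local tolls.

**Corollary 2.** Fix d ≥ 1 and a linear local mechanism whose price of anarchy is bounded independently of the number of players. For some ε > 0, finding a (1+ε)-equilibrium of the tolled game is PLS-hard.

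Membership in PLS is immediate, since exact equilibria are approximate equilibria. We prove hardness.

### Idea of the proof

A heavy player can dictate the choice of a much lighter one. So, as in [3], circuits can be evaluated with weights that decrease from input to output. A PLS reduction must also feed the light output back to the heavy input. Exact reductions do this with near-ties, which approximate equilibria ignore. We use three gadgets instead.

1. A *lock* turns a light, nearly correct PCP proof into a heavy one, at the price of more errors. Locking by a controller appears in [12]. Using a PCP lets us do it with bounded jumps in cost.
2. The errors can be removed by decoding and re-encoding, but this loses a polynomial factor in weight. A *router* recovers the loss by making one light, correct proof fill polynomially many small locks.
3. An *amplifier* forces these locks to hold nearly the same proof and takes a vote. It doubles the weight without increasing the error bound, so it can be iterated.

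## 2. Three standard tools

Circuits consist of NOR gates of fan-in at most two. We write dist for relative Hamming distance, and dist_μ for the total μ-weight of the coordinates where two strings differ. For a formula with weighted clauses, unsat(ζ) is the weight of the clauses violated by ζ. Clauses have one to three literals, on distinct variables.

The following hold with absolute constants ρ > 0 and Δ. All objects can be constructed in polynomial time.

**Fact A (Spielman [13]).** For each message length n there are circuits Enc and Dec of polynomial size and depth O(log n) such that Dec(y) = w whenever dist(y, Enc(w)) ≤ ρ.

**Fact B (expanders).** On any number of vertices there is a graph whose closed neighbourhoods have size at most Δ, and in which every set of at least a third of the vertices has a closed neighbourhood containing more than half of them. A constant power of a bounded-degree expander has this property.

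**Fact C (Dinur's PCP of proximity).** Let Φ be a satisfiable circuit of size N and depth O(log N), with input set X. Let μ be positive weights on X with polynomially bounded numerators and common denominator. There is a 3-CNF on variables U ⊇ X, with equal clause weights of total at most 1, and a circuit π of depth O(log N), such that:

- If Φ accepts a, then π(a) extends a and satisfies the formula.
- If unsat(ζ) < ρ, then Φ accepts some a with dist_μ(ζ|_X, a) ≤ μ(X)·unsat(ζ)/ρ.

*Derivation.* Dinur's assignment tester [14, §9], with the correction in [15], gives a polynomial-size system of binary constraints over a constant alphabet, whose variables include X. Every accepted input extends to a satisfying assignment. Every assignment violates a fraction of constraints that is at least a constant times the relative distance of its X-part from the accepted inputs. Converting each constraint to a constant-size 3-CNF loses a constant factor.

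For general μ, repeat each input in proportion to its weight and let Φ check that the repetitions agree. Identify the repetitions in the resulting formula, and delete tautologies and repeated literals.

The depth of π is read off from the construction. It starts from the gate values of Φ and performs O(log N) rounds. In each round:

- degree reduction creates copies of old variables;
- powering creates variables listing the values in a constant-radius ball of a constant-degree graph;
- the expander edges and the comparisons with X add only constraints;
- composition creates variables determined by the values in one constraint.

So each honest value is a function of O(1) honest values from the previous round, all over constant alphabets. Each round adds constant depth.

## 3. Penalty systems and gates

A *penalty system* consists of Boolean variables and weighted *terms*. The term w[x₁ = … = x_r = b], with w > 0, r ≤ 4 and b ∈ {0,1}, is *active* if all its variables equal b.

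Given an assignment x, let P_i^b be the total weight of the terms containing i that would be active if x_i were set to b. Let W_i be the total weight of all terms containing i. The assignment is *(α,β)-stable* if

$$P_i^{x_i}\le \alpha P_i^{1-x_i}+\beta W_i\qquad\text{for every } i.$$

**Theorem 3.** There is an absolute constant c₀ such that, for every fixed integer α ≥ 2, finding an (α, α^{−c₀})-stable assignment is PLS-hard.

Sections 3–7 prove this theorem. Fix

$$L=L_0\alpha,\qquad \Lambda=L^6,\qquad \beta=\Lambda^{-44},$$

where L₀ is a sufficiently large absolute integer. Then β ≥ α^{−c₀} for an absolute c₀. We freely use that Λ exceeds any given absolute constant. All statements about values of variables refer to an arbitrary (α,β)-stable assignment.

Stability immediately gives the following.

**Forcing rule.** Let s > 0. If βW_i ≤ s, P_i^b ≥ Ls and P_i^{1−b} ≤ 10s, then x_i ≠ b.

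### Wires

A *direct wire* of weight w from x to g is the term w[x = g = 1]. A *buffered wire* has two private variables x⁻, x⁺ and the terms

$$L^4w[x=x^-=1],\quad L^3w[x^-=0],\quad L^2w[x^-=x^+=0],\quad Lw[x^+=1],\quad w[x^+=g=1].$$

The forcing rule gives x⁻ = 1−x and then x⁺ = x, whatever the value of g. So both kinds of wire act identically on g. Wires are buffered unless declared direct. The buffers are needed only for the network embedding in Section 8.

The *load* of a wire on x is the weight of its term containing x. It is at most L⁴w.

### Gates

A gate g of *strength* s and *threshold* θ has the term Ls[g = 0] and a wire of weight L²s/θ from each of its inputs. Thus **it loads each input by at most Λs/θ**. The default threshold is 1.

Let R_g^b be the contribution to P_g^b of all other terms, such as outgoing wires.

**Lemma 4.** Suppose βW_g ≤ s.

1. If at least θ inputs are 1 and R_g^0 ≤ s, then g = 0.
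2. If at most θ/Λ inputs are 1 and R_g^1 ≤ s, then g = 1.

*Proof.* In the first case P_g^1 ≥ L²s and P_g^0 ≤ 2Ls. In the second, P_g^0 ≥ Ls and P_g^1 ≤ 2s. Apply the forcing rule. ∎

A gate is *plain* if its other terms have total weight at most its strength. All our gates have at most Λ⁶θ inputs, so plain gates satisfy βW_g ≤ s. In particular, a plain gate of threshold 1 computes the NOR of its inputs.

**Implementing circuits.** Suppose a circuit has depth D, and its outputs must have strengths of total s. Working backwards, give each remaining gate a strength equal to its load. Provided the outputs are not loaded beyond their strengths, all gates are plain and the circuit is evaluated correctly. The total load on its inputs is at most

$$(2\Lambda)^D s. \tag{1}$$

## 4. The lock

A *weighted formula* is a 3-CNF with clause weights λ_C > 0 and variable weights ν_v > 0 satisfying

$$\nu_v\ge\sum_{C\ni v}\lambda_C,\qquad \sum_v\nu_v\le 20.$$

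**Lemma 5.** Take a weighted formula in which some variables are designated as *pinned*. Let δ ∈ (0,1] and 0 < s ≤ S satisfy δs/S ≥ Λ^{−38}. There is a linear-size gadget with an input a_v for each variable, a flag u, and an output o_v for each unpinned variable.

It loads an unpinned input by at most Λ⁴sν_v and a pinned input by at most Λ⁹Sν_v/δ. If outgoing wires load u by at most S and each o_v by at most Sν_v, then:

- **Open case (u = 1).** All o_v are 0, and unsat(a) > δ.
- **Closed case (u = 0).** Put ζ_v = a_v for pinned v and ζ_v = 1−o_v otherwise. Then unsat(ζ) ≤ Λ²δ.

A good input therefore forces the lock to close. A closed lock holds a good assignment, although possibly one unrelated to its unpinned inputs.

*Construction.* Put K = Λ³S/δ. Each variable v has a *group* of weight ν_v with two *options*, "v = 0" and "v = 1". Each clause C has a group of weight λ_C with one option per literal. Write λ_p for the weight of the group containing option p. Only the groups and options of pinned variables are called pinned.

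The option "v = b" *matches* if a_v = b. A clause option matches if its literal is the first one in the clause that is true under a. Plain gates compute the indicator χ_p that p matches, as a NOR of at most three possibly negated inputs.

For each option p, create a gate z_p with the single input χ_p. Its strength is sλ_p if p is unpinned and Λ²Kλ_p if p is pinned. Call p *selected* if z_p = 0, and call a group *empty* if none of its options is selected. Add the following.

- **Conflicts.** Add ΛK·min(λ_p, λ_q)[z_p = z_q = 0] when p, q are the two options of a variable, or when p is a clause option and q is the variable option falsifying its literal.
- **Optional conflicts.** Add the same term for every two options of one clause. The lemma holds with or without these.
- **Controller.** Add a variable c and the term Λ⁴S[c = 0]. For each unpinned group G of weight λ_G, add the *group term* Kλ_G[c = 1 and z_p = 1 for all p ∈ G].
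- **Flag.** The gate u has strength Λ²S and input c.
- **Outputs.** The gate o_v has strength Sν_v and inputs u and z_{v=0}. The wire from z_{v=0} is direct.

*Proof.* **Weights.** A gate z_p of strength t causes a load of at most Λ³t on each input read by χ_p. The options reading a_v have total weight at most 5ν_v. This gives the stated input loads.

The conflicts containing z_p weigh at most 3ΛKλ_p. So the pinned z_p are plain, and a pinned option is selected exactly when it matches. The gates u and o_v are also plain. In particular u = 1−c.

For unpinned p we have W_{z_p} ≤ 4ΛKλ_p. Also W_c ≤ 2Λ⁴S/δ. The hypothesis on δs/S gives βW_{z_p} ≤ sλ_p and βW_c ≤ S.

**No conflict is active.** The two options of a pinned variable are not both selected. Every other conflict has weight ΛKλ_p for one of its unpinned options p. If it were active, then P_{z_p}^0 ≥ ΛKλ_p, whereas

$$P_{z_p}^1\le (L^2s+K+L^2S)\lambda_p\le 3K\lambda_p. \tag{2}$$

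This contradicts the forcing rule.

**Open case.** Here c = 0 and all o_v = 0. So R_{z_p}^1 = 0 for every unpinned p. By Lemma 4(2), no non-matching option is selected. Two matching options never conflict, so every matching option has R_{z_p}^0 = 0 and is selected by Lemma 4(1).

The empty groups are therefore exactly the clauses violated by a. If unsat(a) ≤ δ, then counting the wire to u we get

$$P_c^1\le K\delta+\Lambda^3S=2\Lambda^3S,\qquad P_c^0=\Lambda^4S.$$

The forcing rule contradicts c = 0.

**Closed case.** Here c = 1, and ζ_v = 0 exactly when "v = 0" is selected. Let E be the total weight of the empty groups. Stability of c gives KE ≤ αΛ⁴S + S ≤ Λ⁵S, so E ≤ Λ²δ.

Suppose the group of a clause and the groups of its variables are all nonempty. Since no conflict is active, a selected literal of the clause is true under ζ. Using ν_v ≥ Σ_{C∋v} λ_C, we conclude that unsat(ζ) ≤ E. ∎

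## 5. The router

Wiring one string to M locks would load it in proportion to M. The router reduces this to M^{2/5}. It guarantees only that one open lock receives the string, and only when most locks are open.

**Lemma 6.** Let B = Λ⁵ and M = B^D. Let σ > 0 and τ = Λ^{−13}σ. Take flags u₁, …, u_M and variables φ_v with positive weights satisfying Σν_v ≤ 20.

There is a gadget, of size polynomial in M and the length of φ, with output gates a^i_v of strength τν_v for 1 ≤ i ≤ M. It loads each flag by at most σ and each φ_v by at most Λ^{2D}σ.

Suppose its outputs are not loaded beyond their strengths. If more than half of the flags are 1, then u_i = 1 and a^i = φ for some i.

*Proof.* **The graph.** Take layers V₀, …, V_D with |V_k| = B^{D−k}, where V₀ indexes the flags. Split V_{k−1} into blocks of size B, indexed by V_k, and put the graph of Fact B on V_k. The *children* of r ∈ V_k are the members of the blocks indexed by its closed neighbourhood, in a fixed order. Each node has at most ΔB children and at most Δ parents.

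**Demand gates.** For i ∈ V₀ put h_i = u_i. For r ∈ V_k with k ≥ 1, a gate of threshold B/4 and strength Λ^{2k+1}σ reads the bits h_{r′} of the children of r. Let h_r be its negation, with strength Λ^{2k}σ. Call r *hungry* if h_r = 1.

For each child r′ of r, a gate q_{rr′} of strength Λ^{2k+2}τ is to be 0 exactly when r′ is the first hungry child of r. It is the negation of the NOR of ¬h_{r′} and the bits of the earlier children. This depth-three formula loads each bit it reads by at most Λ^{2k+5}τ.

**Data gates.** For each coordinate v create the following.

- For r ∈ V_k, a gate g_{r,v} of strength Λ^{2k+1}τν_v. At the root its input is φ_v. At any other node its inputs are the gates e on the arcs from its parents.
- For each arc from r ∈ V_k to a child r′, a gate e_{rr′,v} of strength Λ^{2k}τν_v. Its inputs are q_{rr′} and, by a direct wire, g_{r,v}.
- For i ∈ V₀, the output a^i_v, with input g_{i,v}.

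**Loads.** A bit h_{r′} in layer k−1 has load at most

$$4\Delta\Lambda^{2k+2}\sigma/B+\Delta^2B\Lambda^{2k+5}\tau\le\Lambda^{2k-2}\sigma.$$

The load on q_{rr′} is at most 20Λ^{2k+1}τ. The load on e_{rr′,v} is at most Λ^{2k}τν_v. So all gates are plain, except possibly the g_{r,v} outside V₀. The load on φ_v is at most Λ^{2D+2}τν_v ≤ Λ^{2D}σ.

For each r, at most one q_{rr′} is 0. Hence for each v at most one e_{rr′,v} is 1. Since these wires are direct, g_{r,v} has R¹ ≤ L²Λ^{2k}τν_v, which is below its strength. It has R⁰ = 0, and its total incident weight is at most Λ⁷ times its strength. By Lemma 4, it too computes NOR.

**Correctness.** By Lemma 4, a node with at least B/4 hungry children is hungry, and a node with none is not.

If more than half of V_{k−1} is hungry, then at least a third of its blocks contain at least B/4 hungry nodes. By Fact B, more than half of V_k is hungry. So the root is hungry, and following first hungry children gives a path to some i with u_i = 1.

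For a non-root node r′, the value 1−g_{r′,v} is the OR of 1−g_{r,v} over the parents r whose first hungry child is r′. By induction down the layers, this value is φ_v on the path and 0 off it. Hence a^i = φ. ∎

## 6. The amplifier

We reduce from the following standard PLS-complete problem [16]. Given circuits

$$F:\{0,1\}^n\to\{0,\dots,2^m-1\},\qquad \mathrm{next}:\{0,1\}^n\to\{0,1\}^n,$$

of total size N, find x with F(next(x)) ≤ F(x).

A *witness* w consists of an m-bit threshold t(w), a point x, and claimed gate values for the circuit testing F(x) ≥ t(w). It is *valid* if these values are correct and the test accepts. Validity can be checked in depth O(log N).

Use Fact A to encode witnesses, and padded thresholds, as strings of length ℓ. Put δ = Λ^{−8}.

**The formula Ψ₁.** Apply Fact C, with μ_v = 1/ℓ, to a circuit accepting

$$\{(\mathrm{Enc}(t(w)),\mathrm{Enc}(w)) : w\text{ valid}\}.$$

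Such a circuit decodes, checks validity and re-encodes, so it has logarithmic depth. Call its two input blocks X₀ and X₁.

We obtain a formula Ψ₁ on variables U₁, and a logarithmic-depth circuit mapping each valid w to a satisfying assignment π₁(w). Set ν_v = μ_v + Σ_{C∋v} λ_C, with μ_v = 0 outside X₀ ∪ X₁. Then Σν_v ≤ 5, and ν_v ≥ 1/ℓ on X₁. Here and below, variables of weight zero are deleted.

**The formula Ψ₂.** Apply Fact C again, with weights ν, to a circuit accepting {π₁(w) : w valid}. This circuit decodes w from X₁, checks it and recomputes π₁(w). We obtain variables U₂ ⊇ U₁ and a logarithmic-depth map π₂ whose value at a valid w extends π₁(w).

For each v ∈ X₁, add a new variable v̂ and two clauses of weight δ/ℓ expressing v = v̂. Call the result Ψ₂. Its variable weights are ν′_v = ν_v + Σ_{C∋v} λ_C, where the sum is over clauses of Ψ₂ and ν_v = 0 outside U₁. Their total is at most 20, and ν′_{v̂} = 2δ/ℓ ≤ ν_v.

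The purpose of Ψ₂ is to certify that an assignment is close to the *specific* proof π₁(w). This makes a coordinatewise vote meaningful.

Call a string ξ on U₁∖X₀ *good for t* if, on these coordinates, dist_ν(ξ, π₁(w)) ≤ δ for some valid w with t(w) = t. In that case

$$\mathrm{Dec}(\xi|_{X_1})=w,\qquad \mathrm{unsat}_{\Psi_1}(\mathrm{Enc}(t),\xi)\le\delta. \tag{3}$$

**Lemma 7.** For each S > 0 there is a gadget of size poly(N) with context inputs indexed by X₀, and with data inputs ξ_v and output gates ξ′_v indexed by U₁∖X₀. It loads ξ_v by at most Sν_v and each context input by at most Λ⁴⁴S. The gate ξ′_v has strength 2Sν_v.

Suppose its outputs are not loaded beyond their strengths. If the context is Enc(t) and ξ is good for t, then ξ′ is good for t.

*Construction.* Let M = Λ^{5D}, with D chosen below, and let S₂ = Λ²S/M.

1. The *main lock* is a lock for Ψ₁ with X₀ pinned. It reads the context and ξ. Its parameters (δ, s, S) in Lemma 5 are (Λ^{−8}, Λ^{−4}S, Λ²⁶S). For v ∈ X₁, a gate y_v of strength Λ²⁵Sν_v negates its output o_v.
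2. A circuit computes φ = π₂(Dec(y)), with strength Λ^{2D}S₂ at each output.
3. There are M *small locks* for Ψ₂, with parameters (Λ^{−13}, Λ^{−17}S₂, S₂). The variables v̂ are pinned and read y_v.
4. A router with σ = S₂ and weights ν′ reads φ and the flags of the small locks. Its output a^i supplies the unpinned inputs of small lock i.
5. The gate ξ′_v has threshold M/4. It reads the outputs o_v^1, …, o_v^M of the small locks.

*Proof.* **Weights.** Both parameter triples satisfy the hypothesis of Lemma 5. That lemma gives the claimed loads on ξ and the context.

A small lock loads a^i_v by at most Λ^{−13}S₂ν′_v, which is the strength the router provides. Its flag has outgoing load at most S₂. Its output o_v^i has load at most 8ΛSν_v/M ≤ S₂ν′_v.

Together, the small locks load y_v by at most M·Λ⁹·S₂ν_v·Λ¹³ = Λ²⁴Sν_v. Let D₀ = O(log N) be the depth of the circuit in step 2. By (1), it loads y_v by at most

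$$(2\Lambda)^{D_0}\,|U_2|\,\Lambda^{2-3D}S.$$

Choose D = O(log N) so that this is at most S/ℓ ≤ Sν_v. Then y_v is plain, and it loads the main lock's output by at most Λ²⁶Sν_v, as permitted. Since Λ is fixed, M is polynomial in N.

**The main lock determines a witness.** By (3), the main lock is closed. Its assignment equals Enc(t) on X₀ and y on X₁, and violates weight at most Λ^{−6}. By Fact C there is a valid w′ with

$$\mathrm{dist}(\mathrm{Enc}(t),\mathrm{Enc}(t(w')))+\mathrm{dist}(y,\mathrm{Enc}(w'))\le 2\Lambda^{-6}/\rho\le\Lambda^{-5}.$$

Hence t(w′) = t, Dec(y) = w′ and φ = π₂(w′).

**At least half of the small locks are closed.** Otherwise Lemma 6 gives an open small lock whose input is (π₂(w′), y). This input violates only equality clauses, of total weight at most δΛ^{−5} = Λ^{−13}. That contradicts the open case of Lemma 5.

**Closed small locks nearly agree.** The assignment ζ^i of a closed small lock violates weight at most Λ^{−11}. Its equality clauses give

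$$\mathrm{dist}(\zeta^i|_{X_1},y)\le\Lambda^{-3}.$$

By Fact C there is a valid w_i with

$$\mathrm{dist}_\nu(\zeta^i|_{U_1},\pi_1(w_i))\le5\Lambda^{-11}/\rho\le\Lambda^{-10}. \tag{4}$$

Since ν_v ≥ 1/ℓ on X₁, we get dist(Enc(w_i), y) ≤ 2Λ^{−3} ≤ ρ. Therefore w_i = Dec(y) = w′.

**The vote.** Suppose at most M/(4Λ) closed locks disagree with π₁(w′) at coordinate v.

- If π₁(w′)_v = 0, at least M/4 inputs of ξ′_v are 1, so ξ′_v = 0.
- If π₁(w′)_v = 1, at most M/(4Λ) inputs are 1, because open locks output 0. So ξ′_v = 1.

By (4) and Markov's inequality, the remaining coordinates have ν-weight at most 4Λ·Λ^{−10} ≤ δ. So ξ′ is good for t. ∎

## 7. Proof of Theorem 3

For j = 0, …, m−1, build a *column* of k_j amplifiers in series, with scales S = 1, 2, 4, …, 2^{k_j−1} and a common context. Each amplifier has the output strength that the next one requires. The last outputs have strengths 2^{k_j}ν_v.

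Apply Dec to the X₁-part of the output of column j, and let x_j be the point in the resulting witness. For j = m−1, …, 0 define

$$t_j=2^j+\sum_{i>j}b_i2^i,\qquad b_j=\begin{cases}1&\text{if }F(x_j)\ge t_j,\\0&\text{otherwise.}\end{cases}$$

Let x\* be x_j for the least j with b_j = 1, or 0ⁿ if there is no such j. Add two kinds of polynomial-size circuits.

- A *context circuit* A_j reads the outputs of the columns i > j and supplies Enc(t_j) to column j.
- A *feedback circuit* reads all column outputs. For each j it forms the witness with threshold t_j, point next(x\*) and correctly computed gate values. It applies π₁ and supplies the result to the data inputs of column j, with strengths ν_v.

**Choice of weights.** By (1), the feedback circuit loads each column output by at most 2^{poly(N)}, independently of the column lengths. Strength Λ⁴⁴2^{k_i} suffices for each output of A_i, so A_i loads its inputs by at most 2^{k_i+poly(N)}.

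Column j is read only by the feedback circuit and by the A_i with i < j. Also ν_v ≥ 1/poly(N). So k_j = (j+1)p(N), for a sufficiently large polynomial p, keeps all loads within the output strengths. The system has polynomial size, and its weights are rationals of polynomial bit length.

**Correctness.** In a stable assignment, all these circuits are evaluated correctly, because their gates are plain. Put T = Σ_j b_j2^j. By the definition of x\*, we have F(x\*) ≥ T.

Suppose F(next(x\*)) > F(x\*). Then T < 2^m−1. Let j be the least index with b_j = 0. We have

$$t_j=T+1\le F(\mathrm{next}(x^*)).$$

So the input of column j is good for t_j. Applying Lemma 7 along the column, its output is good for t_j. By (3), F(x_j) ≥ t_j, contradicting b_j = 0.

Hence x\* solves the PLS instance. ∎

## 8. From penalty systems to games

### 8.1 Terms with at most two variables

Take α = 2 and include the optional conflicts. Let H(x) be the total active weight. Replace each group term, of weight w on a group G, by the terms

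$$w[c=z_p=1]\quad(p\in G)\qquad\text{and}\qquad(|G|-1)\,w[c=0],$$

omitting terms of weight zero. Write H′ and W′_i for the total active weight and the incident weights of the new system. Then W′_i ≤ 5W_i.

Put κ = β/5. Call x *flat* if flipping any variable i lowers H′ by at most κW′_i.

**Lemma 8.** Every flat assignment is (2,β)-stable for the original system. Hence finding a flat assignment is PLS-hard.

*Proof.* Up to an additive constant, we replaced w·c·∏z_p by w·c·(1 − Σ(1−z_p)). The second expression never exceeds the first. They agree when at most one option of G is selected.

In a flat assignment x, no unpinned group has two selected options. Indeed, the bound (2) still holds, so deselecting one of them would lower H′ by at least (Λ−3)Kλ_p > βW_{z_p}.

So if x′ is obtained from x by flipping i, then

$$P_i^{x_i}-P_i^{1-x_i}=H(x)-H(x')\le H'(x)-H'(x')\le\beta W_i.\qquad∎$$

### 8.2 Proof of Theorem 1(a)

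Take a vertex for each variable and two extra vertices r₀, r₁.

- For a term w[x_i = b] of H′, add an edge {i, r_b} of weight w.
- For a term w[x_i = x_j = b], add a triangle on i, j, r_b with edge weights w/2.
- Join r₀ and r₁ by an edge whose weight is ten times the total of all other edges.

Vertex i has weighted degree deg(i) = W′_i. Consider any cut with the property

$$\text{no vertex } v \text{ gains more than }\kappa\deg(v)\text{ by switching.} \tag{5}$$

Such a cut separates r₀ from r₁. Set x_i = b when i is on the side of r_b. The edges of a term of weight w contribute 0 to the cut if the term is active, and w otherwise. So the cut weight is a constant minus H′, and x is flat.

Thus finding a cut satisfying (5) is PLS-hard. Every (1+κ)-equilibrium satisfies (5). ∎

### 8.3 Proof of Theorem 1(b) and Corollary 2

Let f ≥ 0 be a fixed function with f(k+1) > f(k) for some k ≥ 1. For each edge e of the cut game, create resources e⁰ and e¹ with perceived latency w_e·f(x). A vertex choosing side b uses e^b for every incident edge e. Add k−1 players whose only strategy uses all resources.

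The cost of vertex v is

$$f(k)\deg(v)+\big(f(k+1)-f(k)\big)\cdot(\text{uncut weight at }v)\le f(k+1)\deg(v).$$

Hence every (1+ε)-equilibrium with ε = κ(1 − f(k)/f(k+1)) satisfies (5). Taking f(x) = x and k = 1 proves Theorem 1(b).

For Corollary 2, take f(x) = x^d + τ(x). If f were nonincreasing, then n players sharing one of n identical parallel links would be in equilibrium. Their social cost would be n^{d+1}, against an optimum of n. So a bounded price of anarchy implies that a suitable k exists. ∎

### 8.4 Proof of Theorem 1(c)

Create a player for each variable and a resource for each term. Strategy (i,b) uses the terms that require x_i = b.

**Large d.** Use the system of Theorem 3 without the optional conflicts. Give a term of weight w with r variables the latency w(x/r)^d. Since r ≤ 4, the cost of strategy (i,b) lies between P_i^b and P_i^b + (3/4)^d W_i. So an α-equilibrium is (α, α(3/4)^d)-stable. Theorem 3 applies with

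$$\alpha=\big\lfloor(4/3)^{d/(c_0+1)}\big\rfloor=2^{\Omega(d)}$$

as soon as this integer is at least 2.

**Linear latencies.** Use H′, and give a term of weight w the latency wx. The optional conflicts of one clause all have the same weight w. Merge them into a single resource of latency wx, used by the 0-strategies of all options of that clause.

The cost of (i,b) is now the quantity P_i^b for H′, plus a constant between 0 and W′_i. Add a private resource to each strategy so that this constant is exactly W′_i. All costs of player i are then at most 2W′_i, and cost differences equal differences of H′. So every (1+κ/2)-equilibrium is flat.

For small enough γ, the linear construction covers the finitely many degrees missed by the first construction. In both games each resource has at most four possible users. It remains to realize them as networks.

**The incidence graph is a forest.** Join each strategy to its resources, ignoring the merged resources. Each resource is used only by 0-strategies or only by 1-strategies. Resources with one user are leaves, so we may ignore them too.

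Among 0-strategies, each buffer forms its own component. The conflicts form one tree for each formula variable in each lock: its two options are joined, and each clause option hangs from one variable option.

Among 1-strategies, each buffer variable lies in only one shared resource. So buffered wires lie on no cycle and may be deleted. The receivers of direct wires, namely the gates o_v and e_{rr′,v}, then become leaves and may be deleted with those wires. Only the controller terms remain. Within a lock, these all contain c and are otherwise disjoint. So there is no cycle.

**The network.** Make each resource an arc with its own endpoints, and give each player a new source and sink. Order the resources of each strategy arbitrarily, with its merged resource, if any, last. Connect them in this order from the player's source to her sink, using private arcs of latency zero.

Consider a directed walk that avoids merged resources. Record each change from one strategy's connecting arcs to another's, together with the resource where it occurs. Consecutive changes occur at different resources, because the walk moves forward along a strategy between them. So the record is a non-backtracking walk in a forest and never returns to a strategy. Since merged resources lead only to sinks, the network is acyclic.

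A path from the source of player i to her sink starts and ends on strategies of i. These carry the same bit b, since no resource is shared by a 0-strategy and a 1-strategy. If the path avoids merged resources, it therefore never changes strategy.

Otherwise a merged resource is the last resource on the path, and (i,b) is one of its users. These users lie in different trees, because the variables of a clause are distinct. So the path must also arrive at the merged resource along (i,b), and again it never changes strategy.

Each player thus has exactly her two intended paths, with the intended costs. ∎

## 9. What remains open

The constants ε and γ obtained here are very small, and we have not optimized them. Unless PLS problems are solvable in polynomial time, the best achievable factor for linear latencies lies between 1+ε and about 1.61. For general games of degree d it lies between 2^{Ω(d)} and 2^{O(d log d)}. Determining these thresholds remains open, as does the case of undirected networks.
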